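# Degree bounds for invariants of reductive groups in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a reductive group $G$ in characteristic $p>0$ and a sufficiently large bound on the weights of its representations. We determine the worst-case growth, in $n=\dim V$, of the degree needed to generate $K[V]^G$. It is bounded if $G$ is linearly reductive, linear if $G$ is any other finite extension of a torus, and $2^{2^{\Theta(n)}}$ in all remaining cases. In particular, Derksen's polynomial bound fails for $\mathrm{SL}_2$ in every positive characteristic, and Symonds's bound fails for finite group schemes. We also give an explicit bound for the null cone over $\mathbb Z$, answering a question of Derksen and Makam. It yields Weyl's polarization theorem for all representations of a connected reductive group once $p$ exceeds an explicit polynomial in the weights.

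## 1. Introduction

Let $K$ be an algebraically closed field, $G$ a reductive group over $K$, not necessarily connected, and $V$ a finite-dimensional rational $G$-module. Write $\beta(G,V)$ for the least $d$ such that $K[V]^G$ is generated in degrees at most $d$.

Fix a maximal torus $T\subseteq G^\circ$ and a basis of its cocharacter lattice. For a character $\chi$, let $\|\chi\|$ be the maximum of $|\langle\chi,\eta\rangle|$, where $\eta$ runs over this basis and all coroots. Call a module **$w$-bounded** if all its weights have norm at most $w$. For integers $w\ge2$ and $n\ge1$, put
$$\beta_G(w,n)=\sup\{\beta(G,V): V\text{ is }w\text{-bounded},\ \dim V\le n\}.$$

### Previous results

In characteristic zero, Derksen [D], improving on Popov, proved that $\beta_G(w,n)$ is bounded by a polynomial in $w$ and $n$. By Weyl's polarization theorem, it is even bounded independently of $n$.

In characteristic $p$, finite groups are understood. If $p\nmid|G|$, then $\beta(G,V)\le|G|$, by Fleischmann [Fl] and Fogarty [Fo]. Otherwise the worst case is linear in $n$, by Richman's lower bound [R] and Symonds's upper bound [Sy].

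For connected groups other than tori, the known upper bounds concern special representations. There are polynomial bounds for quivers [DM2]. For modules over $\mathbb Z$ whose duals have good filtrations, Derksen and Makam [DM1] proved Weyl's theorem in sufficiently large characteristic. Their threshold depends on a number $\delta_{\mathbb Z}$ for which they had no explicit bound, and they end by asking for one. I know of no previous explicit degree bound valid for all representations.

The lower bounds I know are linear in $n$ for a fixed group [DKZ] or finite group scheme [KLO], and singly exponential when the group grows with the representation [DM3].

### New results

**Theorem A.** *Let $G$ be reductive in characteristic $p>0$. For every sufficiently large fixed $w$, as $n\to\infty$,*
$$
\beta_G(w,n)=
\begin{cases}
O(1)&\text{if }G^\circ\text{ is a torus and }p\nmid[G:G^\circ],\\
\Theta(n)&\text{if }G^\circ\text{ is a torus and }p\mid[G:G^\circ],\\
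2^{2^{\Theta(n)}}&\text{if }G^\circ\text{ is not a torus.}
\end{cases}
$$

The first case is a standard consequence of known results, and the second extends the theorems of Richman and Symonds. The third is the main result. Its two halves hold in the following stronger forms.

**Theorem B.** *Let $G$ be connected reductive in characteristic $p>0$, and not a torus. Let $U$ be a maximal connected unipotent subgroup, with Frobenius kernels $U_r$. There are a constant $C$, depending only on the root datum and the norm, and constants $C',r$, depending also on $p$, with the following property. For every $k\ge1$ there is a $Cp^6$-bounded $G$-module $V$ with $\dim V\le C'k$ such that*
$$\beta(\Gamma,V)\ge \tfrac12\,2^{2^k}$$
*for every closed subgroup scheme $\Gamma$ with $U_r\subseteq\Gamma\subseteq G$.*

Taking $G=\mathrm{SL}_2$ also gives doubly exponential growth for the additive group and for the fixed finite group scheme $\alpha_{p^r}$.

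**Theorem C.** *In every characteristic, $\beta_G(w,n)\le w^{2^{Cn}}$, where $C$ depends only on $\dim G$ and $[G:G^\circ]$.*

The null cone behaves much better. For a graded ring $R$ with $R_0=\mathbb Z$, let $\delta_{\mathbb Z}(R)$ be the least $d$ such that $R$ is finite over the subring generated in degrees at most $d$.

**Theorem D.** *Let $G$ be a split connected reductive group over $\mathbb Z$ of relative dimension $g\ge2$. Put $\Lambda=(2gw)^{g(g+1)}$.*

1. *Over every $K$, the null cone of every $w$-bounded $G_K$-module is defined by homogeneous invariants of degree at most $\Lambda$.*
2. *Every $w$-bounded $G$-module $V$ that is free of finite rank over $\mathbb Z$ satisfies $\delta_{\mathbb Z}(\mathbb Z[V]^G)\le\Lambda$.*
3. *If $\operatorname{char}K>\Lambda^3$, then every $w$-bounded $G_K$-module $V$ satisfies $\beta(G_K,V)\le\Lambda^3$. Moreover, for $m\ge n=\dim V$, the $\mathrm{GL}_m$-translates of any generating set of $K[V^n]^G$ generate $K[V^m]^G$.*

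Thus, for a fixed root datum with at least one root, the change from doubly exponential to bounded behaviour occurs while $p$ lies between two fixed powers of $w$. The constants are not optimized. The modules in Theorem B are not semisimple, and no such lower bound is claimed for simple modules.

### Conventions

We write $S(X)$ for a symmetric algebra and $x_\alpha(a)$ for root elements. The induced, Weyl and simple modules are $\nabla(\lambda)$, $\Delta(\lambda)$ and $L(\lambda)$. Standard facts about them are in [J]. Two further facts are used repeatedly.

**(F1)** On a $w$-bounded module, $x_\alpha(a)$ acts by a polynomial in $a$ of degree at most $w$, since the coefficient of $a^i$ shifts weights by $i\alpha$. Hence, on the big cell of $G^\circ$, the matrix coefficients are Laurent polynomials in $\dim G$ variables with all exponents in $[-w,w]$.

**(F2)** A zero-sum sequence in $\mathbb Z^\ell$ whose terms have sup norm at most $M$ can be partitioned into zero-sum subsequences of length at most $(2\ell M+1)^\ell$. Indeed, by the Steinitz lemma [GS], a zero-sum sequence can be ordered so that its partial sums have norm at most $\ell M$. In a minimal zero-sum sequence these partial sums are distinct.

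## 2. The lower bound

Let $A$ be a matrix of linear forms. The polynomials linear in new variables $y_j$ and killed by the derivations $\sum_jA_{ij}\,\partial/\partial y_j$ are the syzygies of $A$. These can require doubly exponential degree, but the number of derivations grows with $A$. We will instead store $A$ in a representation of a fixed group. Nonsplit extensions were used by Kemper and by Kohls to produce invariant rings that are not Cohen–Macaulay (see [Ko]), and they are the basic tool here too.

Let $G$ be as in Theorem B. Choose the positive roots to be those of $U$, and fix a simple root $\alpha$. Let $F$ be the Frobenius endomorphism of the split form over $\mathbb F_p$. The twist $M^{[s]}$ is the vector space $M$ with $G$ acting through $F^s$. Conditions such as $a^p=0$ refer to points over arbitrary commutative $K$-algebras.

### 2.1. A sparse matrix with large syzygies

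We use the theorem of Mayr and Meyer [MM], in the form due to Bayer and Stillman [BS]:

> For every $k$ and over every field, there are $O(k)$ polynomials $u_i$ of absolutely bounded degree, each a monomial or a difference of two monomials, whose syzygy module is not generated by vectors with entries of degree less than $2^{2^k}$.

**Lemma 2.1.** *There are a vector space $X$ and a matrix $A$ whose entries span $X$, with $b=O(k)$ columns and at most two nonzero entries in each column, such that $\ker A\subseteq S(X)^b$ is not generated in degrees less than $2^{2^k}$.*

*Proof.* Let $X$ have as a basis the variables $x$ occurring in the $u_i$ and a new variable $t$. Index the rows by the divisors $m$ of the monomials occurring in the $u_i$, with basis vectors $c_m$. There are $O(k)$ rows.

For each $m\ne1$, choose a variable $x_m$ dividing $m$ and take the column $tc_m-x_mc_{m/x_m}$. For each $u_i=m-m'$, take the column $tc_m-tc_{m'}$. If $u_i=m$, take $tc_m$.

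Set $t=1$. The columns of the first kind generate the kernel of the $K[x]$-linear map $c_m\mapsto m$, and this map sends the other columns to the $u_i$. So a coordinate projection maps $\ker(A|_{t=1})$ onto the syzygy module of the $u_i$. By homogenization, $\ker A$ maps onto $\ker(A|_{t=1})$. Neither map increases degrees. ∎

### 2.2. A fixed extension

Put $\lambda=2p\rho$, where $2\rho$ is the sum of the positive roots. Let
$$P=\nabla(\lambda),\qquad P_0=\operatorname{soc}P=L(2\rho)^{[1]}.$$
The sum of the weight spaces $P_{\lambda-i\alpha}$ is the induced module for the Levi subgroup of $\alpha$ [J, II.5.21]. It therefore has a basis $v_i=\mathsf x^{2p-i}\mathsf y^i$, for $0\le i\le2p$, on which $x_\alpha(a)$ acts by $\mathsf x\mapsto\mathsf x$ and $\mathsf y\mapsto\mathsf y+a\mathsf x$.

Let $e\in\operatorname{End}(P)$ be the projection onto $\langle v_0,\dots,v_{p-1}\rangle$ along the other weight spaces. Then
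$$x_\alpha(a)v_1=v_1+av_0,\qquad eP_0=Kv_0,\qquad e\,x_\alpha(a)=x_\alpha(a)\,e\ \text{ if }a^p=0. \tag{1}$$
The second statement holds because the weights of $P_0$ differ from $\lambda$ by $p$ times an element of the root lattice. For the third, $(\mathsf y+a\mathsf x)^p=\mathsf y^p$ shows that $\langle v_p,\dots,v_{2p}\rangle$ is stable. The image of $e$ is stable too, as is the sum of the weight spaces outside $\lambda+\mathbb Z\alpha$.

### 2.3. A family of modules with bounded weights

Since $v_1\notin P_0$, the socle $P_0$ is not a direct summand of $P$. Thus $\operatorname{Hom}(P/P_0,P_0)$ has a composition factor $L$ with $H^1(G,L)\ne0$. It is nontrivial, since $H^1(G,K)=0$, and it is $O(p)$-bounded.

Choose a cocycle $\xi:G\to L$ that is not a coboundary. For $0\le i\le3$, put $L_i=L^{[i]}$ and $\xi_i=\xi\circ F^i$. The $L_i$ are pairwise nonisomorphic nontrivial simple modules. No $\xi_i$ is a coboundary, because $F$ is bijective on $G(K)$.

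We now use the cross-ratio family from the classical four subspace problem. For $t\in K$, let $\ell_0^t,\dots,\ell_3^t$ be the linear forms $z_1,\ z_2,\ z_1+z_2,\ z_1+tz_2$ on $K^2$. Define a $G$-module $N_t$ on the vector space $\bigoplus_iL_i\oplus K^2$ by
$$\gamma\cdot\big((l_i)_i,z\big)=\big((\gamma l_i+\ell_i^t(z)\xi_i(\gamma))_i,\ z\big).$$
It has the trivial module $K^2$ as a quotient. Its dimension and weights do not depend on $t$.

**Lemma 2.2.** *We have $\operatorname{End}_G(N_t)=K$, and $\operatorname{Hom}_G(N_t,N_{t'})=0$ for $t\ne t'$.*

*Proof.* By Schur's lemma, a homomorphism has the form
$$((l_i),z)\mapsto((c_il_i+b_i(z)),Mz),$$
with scalars $c_i$ and linear maps $b_i$ and $M$. Equivariance says that
$$\big(c_i\ell_i^t(z)-\ell_i^{t'}(Mz)\big)\xi_i(\gamma)=\gamma b_i(z)-b_i(z).$$
Since $\xi_i$ is not a coboundary and $L_i^G=0$, we get $\ell_i^{t'}M=c_i\ell_i^t$ and $b_i=0$. The equations for $i=0,1,2$ show that $M$ is a scalar $c$ and that $c_0=c_1=c_2=c$. The last equation gives $c_3=c$ and $c(t-t')=0$. ∎

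### 2.4. The representation

Take $A$ from Lemma 2.1. Choose distinct $t_1,\dots,t_b\in K$ and put $N=\bigoplus_jN_{t_j}$. By Lemma 2.2, the projections $\pi_1,\dots,\pi_b$ form a basis of $\operatorname{End}_G(N)$.

Let $\overline N=\bigoplus_jK^2$ be the trivial quotient of $N$. For each column $j$, choose a set $I_j$ of two rows containing its nonzero entries. Name the basis vectors of the $j$-th copy of $K^2$ as $n_{ij}$, with $i\in I_j$.

Give $X$ the trivial action, and define a surjective $G$-map
$$\varepsilon:N\to\overline N\to X,\qquad n_{ij}\mapsto A_{ij}.$$
Let $N'\subseteq N$ be the preimage of the span of the vectors $\sum_{j:\,i\in I_j}n_{ij}$, one for each row $i$. For $f=(f_j)\in S(X)^b$, we then have
$$Af=0\iff \sum_j\varepsilon(\pi_jn)f_j=0\quad\text{for all }n\in N'. \tag{2}$$

Choose an integer $h=O(p^4)$, independent of $k$, such that $N$ is $h$-bounded. Let $q=p^s$ be the least power of $p$ exceeding $2h$. Put $\mathbf P=P^{[s]}$ and $\mathbf P_0=P_0^{[s]}$, and define
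$$
Y=\frac{\mathbf P\otimes N}{\mathbf P_0\otimes\ker\varepsilon},\qquad
Y'=\frac{\mathbf P\otimes N}{\mathbf P_0\otimes N'},\qquad
\mathcal E=\{B\in\operatorname{End}(\mathbf P):B\mathbf P_0\subseteq\mathbf P_0\}.
$$
Here $G$ acts on $\mathcal E$ by conjugation. Our representation is
$$V=Y^*\oplus Y'\oplus\mathcal E\oplus\mathbf P_0.$$
Since $q=O(p^5)$, it is $O(p^6)$-bounded. Its dimension is at most $C'k$.

We regard elements of $K[V]$ as polynomial maps $Y'\times\mathcal E\times\mathbf P_0\to S(Y)$. We write $y\otimes n$ also for its class in $Y$ or $Y'$.

### 2.5. Syzygies give invariants

The module $Y$ contains $\mathbf P_0\otimes X$. For $u\in\mathbf P_0$, let $\iota_u:S(X)\to S(Y)$ be the algebra map given by $x\mapsto u\otimes x$.

**Lemma 2.3.** *For every homogeneous $f\in\ker A$ of positive degree, there is $\Phi_f\in K[V]^G$, linear in $Y'$, such that*
$$\Phi_f(y\otimes n,e,v_0)=\sum_j(ey\otimes\pi_jn)\,\iota_{v_0}(f_j). \tag{3}$$

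*Proof.* For $B\in\mathcal E$ and $u\in\mathbf P_0$, define
$$\phi_{B,u}:\mathbf P\otimes N\to S(Y),\qquad y\otimes n\mapsto\sum_j(By\otimes\pi_jn)\,\iota_{Bu}(f_j).$$
This depends polynomially and $G$-equivariantly on $(B,u)$. It is zero if $Bu=0$.

If $B\mathbf P_0$ is a line, then $\phi_{B,u}$ kills $\mathbf P_0\otimes N'$. To see this, assume $Bu\ne0$ and take $y\in\mathbf P_0$ and $n\in N'$. Then $By=cBu$ for a scalar $c$, and (2) gives
$$\phi_{B,u}(y\otimes n)=c\,\iota_{Bu}\Big(\sum_j\varepsilon(\pi_jn)f_j\Big)=0.$$

For arbitrary $B\in\mathcal E$, let $\theta_1,\dots,\theta_m$ be its eigenvalues on $\mathbf P_0$, with multiplicity. Here $m=\dim P_0\ge2$. Put
$$B_i=\prod_{l\ne i}(B-\theta_l),\qquad \Phi_f(\,\cdot\,,B,u)=\sum_{i=1}^m\phi_{B_i,u}.$$
This expression is polynomial in $(B,u,\theta)$ and symmetric in the $\theta_i$. It is therefore polynomial in $(B,u)$. It is $G$-equivariant because conjugation preserves the eigenvalues.

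When the $\theta_i$ are distinct, each $B_i\mathbf P_0$ is a line, so the sum kills $\mathbf P_0\otimes N'$. By density this holds for all $B$. Hence $\Phi_f$ defines an element of $K[V]^G$.

By (1), $e$ lies in $\mathcal E$ and has eigenvalues $1,0,\dots,0$ on $\mathbf P_0$. For $B=e$ we get $B_1=e$, while $B_iv_0=0$ for $i>1$. This gives (3). ∎

### 2.6. Invariants give syzygies

Let $H\subseteq U$ be the scheme-theoretic preimage under $F^s:U\to U$ of $\{x_\alpha(a):a^p=0\}$. It is normalized by $T$ and lies in $U_r$, where $r=s+1$. It contains $x_\alpha(a)$ for $a^{pq}=0$. For every positive root $\alpha'$, it also contains $x_{\alpha'}(a)$ for $a^q=0$.

By (1), $H$ fixes $(e,v_0)\in\mathcal E\oplus\mathbf P_0$. The map $e\otimes1$ induces an $H$-equivariant and $T$-equivariant projection of $Y$ onto
$$eY=(v_0\otimes X)\oplus\bigoplus_{i=1}^{p-1}(v_i\otimes N).$$
From now on, identify $X$ with $v_0\otimes X$. The subspace
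$$Z=(v_0\otimes N/N')\oplus(v_1\otimes N)\subseteq Y'$$
is stable under $H$ and $T$. Set
$$\mathcal R=S(eY)^H,\qquad\mathcal M=\operatorname{Hom}_H(Z,S(eY)).$$

Twist the $T$-actions on $eY$ and $Z$ by the character $-q\lambda$. Then $X$ and $v_0\otimes N/N'$ have weight zero, and $v_i\otimes N_\chi$ has weight $\chi-iq\alpha$. Since $T$ normalizes $H$, the ring $\mathcal R$ and its module $\mathcal M$ are graded by both degree and weight. Note that $S(X)\subseteq\mathcal R$.

Define the *depth* of a weight $\nu$ to be $-\langle\nu,\alpha^\vee\rangle$. For $i\ge1$, the depths in $v_i\otimes N$ lie in $[2iq-h,\,2iq+h]$. Consequently:

- a weight vector of $S(eY)$ either lies in $S(X)$ or has depth at least $2q-h$;
- a weight vector of $\mathcal M$ has depth at least $-(2q+h)$.

Our choice of $q$ gives
$$2(2q-h)>2q+h. \tag{4}$$

Let $\mathcal M^0$ be the weight-zero part of $\mathcal M$. It is an $S(X)$-module.

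**Lemma 2.4.** *For every $\psi\in\mathcal M^0$ there is a unique $f\in S(X)^b$ with*
$$\psi(v_1\otimes n)=\sum_j(v_1\otimes\pi_jn)f_j\qquad(n\in N).$$
*It satisfies $Af=0$. Thus $\psi\mapsto f$ is an $S(X)$-linear map $\tau:\mathcal M^0\to\ker A$ that lowers degrees by one.*

*Proof.* For a weight vector $n$, the element $\psi(v_1\otimes n)$ has depth in $[2q-h,2q+h]$. By (4), a monomial of such a depth has exactly one factor outside $X$, and that factor lies in $v_1\otimes N$. So $\psi$ induces a $T$-equivariant map
$$\psi_1:N\to N\otimes S(X),$$
where $S(X)$ has the trivial action.

For a positive root $\alpha'$ and $a^q=0$, the element $x_{\alpha'}(a)\in H$ acts trivially on $\mathbf P$. Hence $\psi_1$ commutes with $x_{\alpha'}(a)$ modulo $a^q$. By (F1), the action on $N$ has degree at most $h<q$ in $a$, so they commute identically. Thus $\psi_1$ is $TU$-equivariant. It is $G$-equivariant because $G/TU$ is complete. Lemma 2.2 now gives $\psi_1=\sum_j\pi_j\otimes f_j$ for unique $f_j$.

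Next work over $K[a]/(a^{pq})$. In both $eY$ and $Z$,
$$x_\alpha(a)(v_1\otimes n)=v_1\otimes x_\alpha(a)n+a^q\,v_0\otimes n.$$
Here we used (1) and the triviality of the $G$-modules $X$ and $N/N'$. Since $\psi$ commutes with $x_\alpha(a)$ and $a^q\ne0$, comparing the components in $S(X)$ gives
$$\psi(v_0\otimes n)=\sum_j\varepsilon(\pi_jn)f_j.$$
The left side vanishes for $n\in N'$. By (2), $Af=0$. ∎

### 2.7. Proof of Theorem B

Let $U_r\subseteq\Gamma\subseteq G$, and suppose that $K[V]^\Gamma$ is generated in degrees at most $\beta$. We may take the generators homogeneous in each of the four summands of $V$.

Let $f\in\ker A$ be homogeneous of positive degree. Then $\Phi_f$ is a linear combination of products of generators. In each product, one factor is linear in $Y'$ and the others are independent of $Y'$.

Evaluate at $(e,v_0)$, restrict from $Y'$ to $Z$, and project $S(Y)$ onto $S(eY)$. These operations are multiplicative and $H$-equivariant. By (3), they send $\Phi_f$ to an element $\psi_f\in\mathcal M^0$ with $\tau(\psi_f)=f$.

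Decompose the images of the generators into weight vectors and keep the terms of total weight zero. This writes $\psi_f$ as a sum of weight-zero products
$$\psi\,a_1\cdots a_l,\qquad\psi\in\mathcal M,\quad a_i\in\mathcal R,$$
whose factors are weight vectors of degree at most $\beta$. By (4) and the two depth estimates, at most one $a_i$ in each nonzero product lies outside $S(X)$. Hence $\psi_f$ is an $S(X)$-linear combination of elements of $\mathcal M^0$ of degree at most $2\beta$.

Applying $\tau$ shows that $\ker A$ is generated in degrees at most $2\beta$. By Lemma 2.1, $2\beta\ge2^{2^k}$. ∎

## 3. The null cone and large characteristic

We prove Theorem D by combining Derksen's use of the degree of an orbit [D] with a quantitative form of Haboush's argument [Ha].

Let $\widetilde G\to G$ be the central isogeny from the product of a simply connected semisimple group and the central torus. The two groups have the same invariants on the modules considered here.

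**Lemma 3.1.** *For every $K$ and integer $h\ge1$, there is a nonzero $\widetilde G_K$-module $E$, defined over $\mathbb Z$, such that $\dim E\le(h+g)^{g-1}$ and*
$$H^1(\widetilde G_K,\operatorname{End}(E)\otimes M)=0$$
*for every $h$-bounded $G_K$-module $M$.*

*Proof.* Taking invariants of the central torus is exact, so we may assume that $\widetilde G$ is semisimple. In characteristic zero, take $E=K$.

If $p\ge h+g$, the highest weights $\mu$ of the composition factors of $M$ satisfy $\langle\mu+\rho,\alpha^\vee\rangle\le p$ for all positive $\alpha$. Thus $L(\mu)=\nabla(\mu)$, which has no higher cohomology [J, II.5.6, II.4.13]. Again take $E=K$.

Otherwise let $q=p^r$ be the least power of $p$ exceeding $h$, so that $q<(h+g)^2$. Let $E$ be the Steinberg module $\Delta((q-1)\rho)$. Its dimension is $q^{|\Phi^+|}\le(h+g)^{g-1}$, where $\Phi^+$ is the set of positive roots. It is simple and injective over the Frobenius kernel $\widetilde G_r$ [J, II.3.18, II.10.2]. Hence the cohomology group in question equals
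$$H^1(\widetilde G_K/\widetilde G_r,Q),\qquad Q=\operatorname{Hom}_{\widetilde G_r}(E,E\otimes M).$$

Evaluation embeds $E\otimes Q$ in $E\otimes M$. Comparing the largest pairings of weights with a coroot $\alpha^\vee$ shows that $\langle\chi,\alpha^\vee\rangle\le h$ for every weight $\chi$ of $Q$ and every root $\alpha$. These pairings are divisible by $q>h$, so they all vanish. Thus $Q$ has only trivial composition factors, and its first cohomology is zero. ∎

**Proof of Theorem D(1).** Let $v$ lie outside the null cone, so that $0\notin\overline{Gv}$. By (F1), $\overline{Gv}$ is the closure of a linear image of an affine chart of $(\mathbb P^1)^g$, embedded with multidegree $(2w,\dots,2w)$. Its degree is therefore at most
$$g!(2w)^g\le D:=(2gw)^g.$$
An affine variety of degree at most $D$ is cut out, as a set, by polynomials of degree at most $D$. For these two facts about degrees, see [He].

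Let $M$ be the module of polynomials of degree at most $D$ vanishing on $Gv$. Evaluation at $0$ is then a surjective $G$-map $M\to K$. Apply Lemma 3.1 with $h=wD$ to its kernel. We obtain an invariant $\Psi\in\operatorname{End}(E)\otimes M$ with $\Psi(0)=1$.

The invariant $\det(1-\Psi)$ vanishes at $0$ and equals $1$ at $v$. Its degree is at most
$$D\dim E\le(wD+g)^g\le\Lambda.$$
One of its homogeneous components of positive degree is nonzero at $v$. ∎

**Proof of Theorem D(2).** Fix $K$ and $v\in V_K$ outside the null cone, and keep the notation above. Consider the lattice
$$W=\operatorname{End}(E_{\mathbb Z})\otimes\bigoplus_{i=1}^D\mathbb Z[V]_i.$$
Lemma 3.1 gives $H^1(\widetilde G_K,W_K)=0$. By the universal coefficient theorem [J, I.4.18], $H^1(\widetilde G,W)\otimes K=0$. The group $H^1(\widetilde G,W)$ is finitely generated [J, II.B.5], so it has no $p$-torsion when $\operatorname{char}K=p$. The same theorem now gives $(W_K)^{\widetilde G}=W^{\widetilde G}\otimes K$.

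Write $1-\Psi=\sum c_i\Psi_i$, with $c_i\in K$ and $\Psi_i\in W^{\widetilde G}$. The coefficients of $\det(\sum t_i\Psi_i)$, as a polynomial in the $t_i$, are integral invariants of degree at most $\Lambda$ without constant term. At least one is nonzero at $v$.

So, at every geometric point of $V$, the vanishing of the homogeneous integral invariants of degrees $1,\dots,\Lambda$ implies the vanishing of all those of positive degree. By Seshadri [Se, Theorems 2 and 3], $R=\mathbb Z[V]^G$ is finitely generated and $\operatorname{Spec}\mathbb Z[V]\to\operatorname{Spec}R$ is surjective. Hence $R_+$ is nilpotent modulo the ideal generated by $R_1,\dots,R_\Lambda$. The graded Nakayama lemma finishes the proof. ∎

**Proof of Theorem D(3).** We use the main theorem of [DM1], together with the bound $\beta(G_K,V_0^m)\le mQ$ established in its proof:

> Let $V_0$ be a $G$-lattice of rank $n_0$ whose dual has a good filtration. Put $Q=\max\{2,\frac38n_0\,\delta_{\mathbb Z}(\mathbb Z[V_0^{n_0}]^G)^2\}$. If $p>2Q(n_0+1)+n_0$, then $\beta(G_K,V_0^m)\le n_0Q$ for all $m$.

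Since $p>w+g$, every simple $w$-bounded module equals both $\Delta(\mu)$ and $\nabla(\mu)$. Thus all $w$-bounded modules are semisimple [J, II.5.6, II.4.13]. Let $V_0$ be the sum of the integral Weyl modules corresponding to these simple modules. Its dual has a good filtration.

Matrix coefficients of nonisomorphic simple modules are linearly independent, so (F1) gives $n_0\le(3w)^g$. By part (2),
$$2Q(n_0+1)+n_0\le2(3w)^{2g}\Lambda^2\le\Lambda^3.$$
Every $w$-bounded $V$ is a direct summand of some $(V_0)_K^m$. Its invariant ring is then a graded quotient of $K[V_0^m]^G$. Hence $\beta(G_K,V)\le n_0Q\le\Lambda^3$.

In particular, every $K[V^m]^G$ is generated in degrees $d<p$. In those degrees, Cauchy's formula is a direct sum decomposition:
$$K[V^m]^G_d=\bigoplus_\mu S_\mu(V^*)^G\otimes S_\mu(K^m).$$
Here $\mu$ runs over partitions of $d$ with at most $n$ parts, and the Schur modules $S_\mu(K^m)$ are simple. Each is therefore spanned by the translates of its nonzero subspace $S_\mu(K^n)$. This proves the polarization statement. ∎

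## 4. The general upper bound

Call a quantity *admissible* if it is at most $w^{2^{Cn}}$, with $C$ depending only on $\dim G$ and $[G:G^\circ]$. Admissible quantities are closed under sums, products and raising to powers of size $2^{O(n)}$.

Dubé's theorem [Du] holds over every field and for every monomial order. It says that an ideal in $k$ variables generated in degrees at most $d$ has a Gröbner basis of degree at most $2(d^2/2+d)^{2^{k-1}}$. Thus elimination from an ideal in $O(n)$ variables preserves generation in admissible degree.

**Lemma 4.1.** *Let $R\subseteq K[V]$ be the invariant ring of a group acting linearly on $V$, where $\dim V\le n$. Let $A\subseteq R$ be a subalgebra generated in admissible degree. If $R$ is integral over $A$ and has the same fraction field, then $R$ is generated in admissible degree.*

*Proof.* Put $r=\dim A\le n$. Choose general linear combinations $f_0,\dots,f_r$ of the generators of $A$. Then $A$ is finite over $K[f_1,\dots,f_r]$, and the extension of fraction fields is separable with primitive element $f_0$.

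Let $\varphi(y_0,\dots,y_r)$ be the minimal polynomial of $f_0$. It generates the ideal obtained by eliminating the coordinates of $V$ from $(y_i-f_i)_i$. Hence it has admissible degree, and so does
$$c=(\partial\varphi/\partial y_0)(f_0,\dots,f_r)\ne0.$$

Put $A'=K[f_0,\dots,f_r]$. By the classical formula for the trace-dual basis, $c$ multiplies the integral closure of $A'$ into $A'$. Thus $cR\subseteq A'$. If $cs$ is invariant for a polynomial $s$, then $s$ is invariant. Therefore
$$cR=A'\cap cK[V].$$
The right side is the image in $A'$ of the elimination ideal
$$K[y]\cap(y_0-f_0,\dots,y_r-f_r,c).$$
It is consequently generated in admissible degree as an ideal of $A'$. Dividing these generators by $c$ gives generators of the $A'$-module $R$ of admissible degree. ∎

**Proof of Theorem C.** We treat semisimple groups, then connected groups, then all reductive groups.

*Step 1: $G$ is semisimple and simply connected.* We may assume $G\ne1$ and take the simple coroots as the basis defining the norm. By Theorem D(1) and Hilbert's criterion [DK, Lemma 2.5.5, Remark 4.7.2], $R=K[V]^G$ is finite over a subalgebra generated in admissible degree. By Lemma 4.1, it remains to generate $\operatorname{Frac}R$ by polynomial invariants of admissible degree. We use the method of Müller-Quade and Beth; see [Ke].

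Put $\mathbb F=K(V)=K(x)$ and
$$I=\{\varphi(x,y)\in\mathbb F[y]:\varphi(x,\gamma x)=0\text{ for all }\gamma\in G\}.$$
Parametrize the big cell by $\gamma(z)$ as in (F1), writing $z_j'$ for $z_j^{-1}$. Then $I$ is obtained by eliminating $z,z'$ from the equations $y=\gamma(z)x$ and $z_jz_j'=1$. So $I$ is generated in an admissible degree $d$.

The space $I_{\le d}$ is the kernel of a matrix with at most $(d+1)^n$ columns and entries in $K[V]_{\le d}$. The entries of its reduced row echelon form are ratios of minors, which have admissible degree. The action of $G$ on the coefficient field $\mathbb F$ preserves $I_{\le d}$, so uniqueness of the echelon form shows that these entries are invariant.

Write the entries in lowest terms. Their numerators and denominators are semi-invariants, and hence invariants, since $G$ has no nontrivial characters. Let $\mathbb F_0$ be the field they generate over $K$.

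The ideal $I$ is generated by polynomials over $\mathbb F_0$. Thus an $\mathbb F_0$-linear projection $\pi:\mathbb F\to\mathbb F_0$, applied to coefficients, preserves $I$. For $f\in R$ we have $f(y)-f(x)\in I$, and therefore $f(y)-\pi(f(x))\in I$. Since $I$ is proper, $f(x)=\pi(f(x))$. Hence $\mathbb F_0=\operatorname{Frac}R$.

*Step 2: $G$ is connected.* Let $G'$ be the simply connected cover of the derived group. By Step 1, $K[V]^{G'}$ is generated by homogeneous $T$-weight vectors of admissible degree. Their weights have admissible norm. The ring $K[V]^G=(K[V]^{G'})^T$ is spanned by the weight-zero monomials in these generators. By (F2), it is generated in admissible degree.

*Step 3: $G$ is arbitrary.* Let $a_1,\dots,a_l$ generate $R^\circ=K[V]^{G^\circ}$ in admissible degree. Let $\Gamma$ be the image of $G$ in $\operatorname{Aut}(R^\circ)$. The coefficients of
$$\prod_{\gamma\in\Gamma}\Big(t-\sum_iu_i\,\gamma a_i\Big),$$
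as a polynomial in $t$ and the $u_i$, have admissible degree. They generate a subalgebra $A\subseteq K[V]^G$ over which $R^\circ$ is integral.

A general $K$-linear combination of the $a_i$ satisfies a separable polynomial of degree $|\Gamma|$ over $A$. Such combinations generate $\operatorname{Frac}R^\circ$, so this field is separable over $\operatorname{Frac}A$, and a general combination is a primitive element. Thus $[\operatorname{Frac}R^\circ:\operatorname{Frac}A]\le|\Gamma|$. It follows that $\operatorname{Frac}A=(\operatorname{Frac}R^\circ)^\Gamma$, and Lemma 4.1 applies. ∎

## 5. Finite extensions of tori and the proof of Theorem A

We use Symonds's theorem [Sy] with Dade's primary invariants:

> If a finite group $\Delta$ acts linearly on an $n$-dimensional space over $K$, then its invariant ring is generated in degrees at most $n|\Delta|$ as a module over a subalgebra generated by $n$ homogeneous invariants of degree at most $|\Delta|$.

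**Proposition 5.1.** *Suppose $G^\circ=T$ is a torus of rank $\ell$. Put $m=[G:T]$ and $\kappa=(2\ell mw+1)^\ell$. Then*
$$\beta_G(w,n)\le D:=nm^2\kappa(\kappa+1).$$
*If $p\nmid m$, then $\beta_G(w,n)\le m\kappa$.*

*Proof.* Let $V$ be $w$-bounded of dimension at most $n$. Put $S=K[V]$, $R=S^T$ and $\Gamma=G/T$. By (F2), $R$ is generated in degrees at most $\kappa$.

If $p\nmid m$, the surjection $S(R_1\oplus\dots\oplus R_\kappa)\to R$ remains surjective on $\Gamma$-invariants. The Fleischmann–Fogarty bound then gives the last assertion.

In general, let $\mathfrak a$ be the span of the homogeneous $G$-invariants of degrees $1,\dots,m^2\kappa$. We prove the following claim by induction on $|\Delta|$. The case $\Delta=\Gamma$ gives the proposition.

*Claim. For each subgroup $\Delta\subseteq\Gamma$, every homogeneous element of $R^\Delta$ of degree greater than $D$ lies in $\mathfrak aR^\Delta$.*

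Transfers $R^{\Delta'}\to R^\Delta$ preserve degree and are $R^\Gamma$-linear. By induction, we may work modulo transfers from proper subgroups. If $\Delta$ is not a $p$-group, the transfer from a Sylow $p$-subgroup is surjective, and we are done.

Suppose $\Delta$ is a $p$-group. Since $T(K)$ is uniquely $p$-divisible, $H^2(\Delta,T(K))=0$. Hence $\Delta$ lifts to a subgroup of $G$ and acts on $S$, permuting its $T$-weight spaces. For an element of $S^\Delta$, the sum of its components over a nontrivial orbit of weights is a transfer from a proper subgroup. Such transfers span an ideal of $S^\Delta$.

Decompose the invariants in Symonds's theorem into weight components. Modulo this ideal, $S^\Delta$ is then spanned by products
$$z\,\theta_1^{c_1}\cdots\theta_k^{c_k}$$
of homogeneous $\Delta$-invariant weight vectors, with
$$\deg z\le nm,\qquad1\le\deg\theta_i\le m,\qquad k\le n\kappa.$$
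The projection $S\to R$ commutes with transfers. So it suffices to prove the claim for products of this form having weight zero.

Write the weight of $z$ as a sum of $\deg z$ weights of $V^*$, and append the weights of the factors $\theta_i$. This is a zero-sum sequence with terms of norm at most $mw$. Partition it by (F2) into zero-sum blocks of length at most $\kappa$. At most $nm$ blocks involve $z$. Our product therefore equals $z'\theta^a$, where $z'\in R^\Delta$ has degree at most $nm^2\kappa$, and $a\in\mathbb N^k$ is a sum of exponent vectors of weight-zero monomials with at most $\kappa$ factors.

By Carathéodory's theorem, $a$ is a nonnegative real combination of at most $k$ of these exponent vectors. If all its coefficients were less than $m$, then $\deg\theta^a\le km^2\kappa$, and the product would have degree at most $D$.

So some coefficient is at least $m$. Then $\theta^a=u^m\theta^{a'}$, with $u,\theta^{a'}\in R^\Delta$ and $1\le\deg u\le m\kappa$. The element $u$ is a root of $\prod_{\gamma\in\Gamma}(t-\gamma u)$, whose nonleading coefficients lie in $\mathfrak a$. Thus $u^m\in\mathfrak aR^\Delta$, which proves the claim. ∎

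**Proof of Theorem A.** If $G^\circ$ is a torus, Proposition 5.1 gives the upper bounds. If also $p\mid[G:G^\circ]$, take a faithful module $W$ of $G/G^\circ$. Richman's theorem [R] gives $\beta(G,W^j)\ge cj$ for some $c>0$ and all $j$. This is the matching lower bound.

If $G^\circ$ is not a torus, Theorem C gives the upper bound. For the lower bound, take the $G^\circ$-module $V$ of Theorem B and form
$$V'=\operatorname{Ind}_{G^\circ}^GV=\bigoplus_{\gamma\in G/G^\circ}\gamma V.$$
Its dimension is $O(k)$, and its weights are bounded independently of $k$.

The restriction map $K[V']^G\to K[V]^{G^\circ}$ is surjective. Indeed, pull a homogeneous invariant of positive degree back along the projection $V'\to V$, and sum its translates over $G/G^\circ$. The sum restricts to the original invariant. Hence $\beta(G,V')\ge\frac12\,2^{2^k}$. Choosing $k$ proportional to $n$ completes the proof. ∎

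## References

- [BS] D. Bayer, M. Stillman, *On the complexity of computing syzygies*, J. Symbolic Comput. 6 (1988).
- [D] H. Derksen, *Polynomial bounds for rings of invariants*, Proc. Amer. Math. Soc. 129 (2001).
- [DK] H. Derksen, G. Kemper, *Computational Invariant Theory*, 2nd ed., Springer, 2015.
- [DKZ] M. Domokos, S. Kuzmin, A. Zubkov, *Rings of matrix invariants in positive characteristic*, J. Pure Appl. Algebra 176 (2002).
- [DM1] H. Derksen, V. Makam, *Weyl's polarization theorem in positive characteristic*, arXiv:1803.03602.
- [DM2] H. Derksen, V. Makam, *Generating invariant rings of quivers in arbitrary characteristic*, arXiv:1610.06617.
- [DM3] H. Derksen, V. Makam, *Polystability in positive characteristic and degree lower bounds for invariant rings*, J. Comb. Algebra 6 (2022).
- [Du] T. Dubé, *The structure of polynomial ideals and Gröbner bases*, SIAM J. Comput. 19 (1990).
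- [Fl] P. Fleischmann, *The Noether bound in invariant theory of finite groups*, Adv. Math. 156 (2000).
- [Fo] J. Fogarty, *On Noether's bound for polynomial invariants of a finite group*, Electron. Res. Announc. Amer. Math. Soc. 7 (2001).
- [GS] V. Grinberg, S. Sevast'yanov, *Value of the Steinitz constant*, Funct. Anal. Appl. 14 (1980).
- [Ha] W. Haboush, *Reductive groups are geometrically reductive*, Ann. of Math. 102 (1975).
- [He] J. Heintz, *Definability and fast quantifier elimination in algebraically closed fields*, Theoret. Comput. Sci. 24 (1983).
- [J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.
- [Ke] G. Kemper, *The computation of invariant fields and a constructive version of a theorem by Rosenlicht*, Transform. Groups 12 (2007).
- [KLO] G. Kemper, C. Liedtke, C. Ott, *On Noether's degree bound for finite group schemes*, arXiv:2505.24752.
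- [Ko] M. Kohls, *On the depth of invariant rings of infinite groups*, arXiv:0711.4740.
- [MM] E. Mayr, A. Meyer, *The complexity of the word problems for commutative semigroups and polynomial ideals*, Adv. Math. 46 (1982).
- [R] D. Richman, *Invariants of finite groups over fields of characteristic $p$*, Adv. Math. 124 (1996).
- [Se] C. S. Seshadri, *Geometric reductivity over arbitrary base*, Adv. Math. 26 (1977).
- [Sy] P. Symonds, *On the Castelnuovo–Mumford regularity of rings of polynomial invariants*, Ann. of Math. 174 (2011).
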